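\documentclass[12pt,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\n}[1]{\Vert #1\Vert}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\ol}{\overline}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\av}{\mathbb{E}_{\ell}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fb}{f_{\mathrm b}}

\begin{document}

\title[Exact loss of regularity for hard spheres]{Exact Loss of $H_x^s$ Regularity for the Hard-sphere Boltzmann Equation}
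\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Chen, Guo, Shen and Zhang showed that the solution map of the hard-sphere Boltzmann equation is not uniformly continuous on Gaussian-weighted $L_v^2H_x^s$ when $s<1$. We prove that for $0<s<1$ solutions can lose derivatives instantly, and we find the exact amount. For a dense set of nonnegative data, the solution lies outside $L_v^2H_x^\sigma$ for all small $t>0$ and all $\sigma>\sigma_*=s(2s+1)/3$. Conversely, for $s\ge\frac12$ every nonnegative datum has a local solution with $\sigma_*$ derivatives. The solution map is H\"older continuous below $\sigma_*$, and continuous but not uniformly continuous at $\sigma_*$. For $s<\frac12$ the converse holds under a bound on the density, and fails in Gaussian-weighted spaces without it.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the Boltzmann equation for hard spheres,
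\begin{equation}\label{B}
(\partial_t+v\cdot\nabla_x)f=Q^+(f,f)-Q^-(f,f),\qquad f(0)=f_0\ge0,
\end{equation}
with $x,v\in\R^3$. The gain and loss terms are
\begin{align*}
Q^+(f,g)&=\int_{\R^3}\int_{\mathbb S^2}f(v^*)g(u^*)|(u-v)\cdot\omega|\,d\omega du,\\
Q^-(f,g)&=fA[g],\qquad A[g]=2\pi\int_{\R^3}|u-v|g(u)\,du,
\end{align*}
where $v^*=v+[(u-v)\cdot\omega]\omega$ and $u^*=u-[(u-v)\cdot\omega]\omega$. With $w_a=e^{a\lra v^2}$, we set
\[
\n f_{X_a^s}=\n{w_af}_{L_v^2H_x^s},\qquad X^s=X_1^s,\qquad \n f_{\cL}=\n{w_1f}_{L_v^1L_x^\infty}.
\]

T.~Chen, Denlinger and Pavlovi\'c \cite{CDP19} proved local well-posedness in Gaussian-weighted spaces for $s>1$. X.~Chen and Holmer \cite{CH} found ill-posedness below $s=1$ for the constant kernel, and soft potentials were treated in \cite{CSZsoft}. For hard spheres and $0\le s<1$, Chen, Guo, Shen and Zhang \cite{CGSZ} constructed bounded pairs of data that are arbitrarily close in $X^s$ and whose solutions separate in $L_v^2H_x^s$. The same threshold was then found near a Maxwellian \cite{CSZeq}. Forward in time, all these examples show norm deflation. They exclude uniform continuity, but leave open whether \eqref{B} has a bounded, or even continuous, flow in $H_x^s$.

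In Lebesgue spaces, He, Jiang, Kuo and Liang \cite{HJKL} developed a small-data theory in weighted $L^3_{x,v}$, whose spatial scaling is that of $s=\frac12$. For large rough data on the torus, nonuniqueness has recently been announced \cite{OAI}.

Our purpose is to determine how much Sobolev regularity the flow keeps when $s<1$. The answer is
\[
\sigma_*=\frac{s(2s+1)}3=s-\frac23s(1-s).
\]
A \emph{solution} will always be nonnegative and mild: along almost every characteristic, $Q^\pm(f,f)$ are integrable in time and \eqref{B} holds in integrated form. We call it \emph{physical} if $\iint\lra v^2f(t)\le\iint\lra v^2f_0<\infty$ for all $t$. The solutions of DiPerna and Lions \cite{DL} are physical.

\begin{theorem}[Loss of regularity]\label{T1}
Let $0<s<1$.
\begin{enumerate}
\item Let $0\le g_0\in X^s$, $\sigma>\sigma_*$ and $\ve>0$. There are $0\le f_0\in C_c^\infty$ and $t\in(0,\ve)$ such that \eqref{B} has a unique physical solution on $[0,t]$, and
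\[
\n{f_0-g_0}_{X^s}<\ve,\qquad\n{f(t)}_{L_v^2H_x^\sigma}>\ve^{-1}.
\]
\item For each $f_0$ in a dense subset of the nonnegative cone of $X^s$, there is $T>0$ such that \eqref{B} has a unique physical solution on $[0,T]$, and
\[
f(t)\notin L_v^2H_x^\sigma\qquad\text{for all }t\in(0,T]\text{ and all }\sigma>\sigma_*.
\]
\end{enumerate}
\end{theorem}

For the converse, let $R\ge1$ be arbitrary, and let $\cU$ be the following set of nonnegative data, with the metric of $X^s$:
\begin{itemize}
\item for $\frac12<s<1$, those with $\n{f_0}_{X^s}<R$;
\item for $s=\frac12$, those in a sufficiently small ball about any given nonnegative datum of norm less than $R$;
\item for $0<s<\frac12$, those with $\n{f_0}_{X^s}<R$ and $\n{f_0}_{\cL}<R$.
\end{itemize}

\begin{theorem}[The exponent is exact]\label{T2}
Let $0<s<1$. There are $T,C>0$ such that every $f_0\in\cU$ has a solution with
\[
f\in C([0,T];X^{\sigma_*}_{1/2}),\qquad \sup_{0\le t\le T}\n{f(t)}_{X_{1/2}^{\sigma_*}}\le C.
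\]
It is unique in the class of Lemma \ref{bounded} if $s<\frac12$, and of Proposition \ref{critical} if $s\ge\frac12$. For $0\le a\le\frac12$, and in the norm $\sup_{t\le T}\n{f(t)}_{X_a^\sigma}$, the solution map on $\cU$ is
\begin{enumerate}
\item H\"older continuous if $0\le\sigma<\sigma_*$;
\item continuous, but not uniformly continuous on any nonempty open set, if $\sigma=\sigma_*$;
\item unbounded on every nonempty open set if $\sigma>\sigma_*$.
\end{enumerate}
\end{theorem}

The last theorem shows that the bound in $\cL$ cannot be dropped for $s<\frac12$. It also extends the failure of uniform continuity in \cite{CGSZ} to $s=1$.

\begin{theorem}\label{T3}
\leavevmode
\begin{enumerate}
\item Let $0\le s<\frac12$ and $a,\ve>0$. There are $0\le f_0\in C_c^\infty$ with $\n{f_0}_{X^s}<\ve$ and $t\in(0,\ve)$ such that the physical solution on $[0,t]$ is unique and $f(t)\notin X_a^0$.
\item Let $0\le s\le1$. There are solutions $f_n,f_n'$ with $C_c^\infty$ data bounded in $X^s$, and times $t_n\to0$, such that
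\[
\n{f_n(0)-f_n'(0)}_{X^1}\to0,\qquad\n{f_n(t_n)-f_n'(t_n)}_{L_v^2H_x^s}\gtrsim1.
\]
\end{enumerate}
\end{theorem}

\begin{remark}
These results classify the Gaussian-weighted scale. Let $0\le s<1$, $\sigma\ge0$ and $0<a\le\frac12$. For short times and nonnegative data near zero, the flow is bounded from $X^s$ to $X_a^\sigma$ if and only if $s\ge\frac12$ and $\sigma\le\sigma_*$. It is uniformly continuous if and only if $s\ge\frac12$ and $\sigma<\sigma_*$. For example, $H_x^{1/2}$ data keep exactly $\frac13$ of a derivative.
\end{remark}

\begin{remark}
We do not decide whether the \emph{unweighted} $L_v^2H_x^\sigma$ norm stays bounded when $s<\frac12$, $0\le\sigma\le\sigma_*$ and no bound in $\cL$ is assumed. By scaling, a positive answer would give $L^2$ bounds on every time interval for arbitrarily large smooth data.
\end{remark}

\subsection{Outline of the Proof}
Along a characteristic the datum is multiplied by $e^{-\Phi}$, where $\Phi$ is the time integral of $A[f]$. For a free flow, velocity averaging \cite{GLPS} gives $\Phi\in H_x^{s+1/2}$ for each $v$. This way of studying regularity goes back to Boudin and Desvillettes \cite{BD}. A function of unit norm in $H^{s+1/2}$ can oscillate with unit amplitude and frequency $\la$ on a ball of radius $r=\la^{-(2s+1)/3}$. Multiplying an $H^s$-normalized bump on that ball by such a function gives an $H^\sigma$ norm of size $r^s\la^\sigma=\la^{\sigma-\sigma_*}$. The proof shows that this heuristic is exact for the nonlinear equation.

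\textbf{Regularity.} The solution itself leaves $H_x^s$, so one might expect the loss to feed back into $A[f]$ and grow. The main step, in Section \ref{S3}, shows that $A[f]$ nevertheless keeps all $s+\frac12$ derivatives. It rests on an averaging lemma with unbounded absorption. In Section \ref{S4}, the sign of $A[f]$ lets us pass from $\Phi$ to $e^{-\Phi}$ without any bound on $\Phi$.

\textbf{Ill-posedness.} As in \cite{CH,CGSZ}, a packet of almost stationary particles is placed where many beams cross. In those works the beams remove the packet. In Sections \ref{S5} and \ref{S6} we confine their velocities to a thin slab and modulate them across it, so that they print an oscillation on the packet.

\textbf{Notation.} Time runs over $[0,T]$ with $T\le1$. For $f=f(t,x,v)$ and $W=W(x,v)$,
\[
f^\#=f(t,x+tv,v),\quad SW=W(x-tv,v),\quad\ol f=\sup_{t}|f^\#|,\quad\cI f=\int_0^T|f^\#|\,dt.
\]
We write $f_h$ for the translate $f(x+h)$ and $\delta_hf=f_h-f$. The mean over $|h|<\ell$ is $\av$, and $L_\ell=\av\delta_h$. The Fourier projection in $x$ onto $\frac12\le\ell|\xi|\le1$ is $P_\ell$. We often use
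\[
\int\phi(h)\frac{dh}{|h|^{3+2\sigma}}=c_\sigma\int_0^\infty\ell^{-2\sigma}\av\phi\,\frac{d\ell}\ell
\]
and the description of $H^\sigma$, $0<\sigma<1$, by differences. Throughout,
\[
\alpha=s+\tfrac12,\qquad\tfrac1p=\tfrac12-\tfrac s3,\qquad\text{so that }H^s\subset L^p.
\]

\section{Space-time Collision Estimates and Local Solutions}\label{S2}

We dominate solutions by means of the gain term alone, following \cite{KS} and its later uses in \cite{CDP21,HJKL,CSZgwp}. The operator $Q^+$ is symmetric (Appendix \ref{App}). Put $\cB(F,G)=\int_0^TQ^+(SF,SG)^\#dt$ and
\begin{equation}\label{map}
(\cT f)^\#(t)=\Pi(0,t)f_0+\int_0^t\Pi(\tau,t)Q^+(f,f)^\#(\tau)\,d\tau,\qquad\Pi(\tau,t)=e^{-\int_\tau^tA[f]^\#}.
\end{equation}
If $F\ge0$ solves
\begin{equation}\label{major}
F=f_0+\cB(F,F),
\end{equation}
then $\cT$ preserves the set $\mathcal C_F=\{0\le f^\#\le F\}$, and on this set
\begin{equation}\label{contr}
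\ol{\cT f-\cT g}\le\cI Q^+(f+g,f-g)+F\,\cI A[f-g].
\end{equation}
Suppose next that $f$ is a solution, and that $g\ge0$ solves \eqref{B} with an added source $F_{\rm err}$. Keeping $A[f](f-g)$ as a damping term in the equation for $f-g$ gives
\begin{equation}\label{comp}
\ol{f-g}\le|f_0-g_0|+\cI F_{\rm err}+\cI Q^+(f+g,f-g)+\ol g\,\cI A[f-g].
\end{equation}

\subsection{Data of Bounded Density}
Write $\n W_{(q)}=\n{w_{1/2}W}_{L_v^1L_x^q}$.

\begin{lemma}\label{bounded}
There is $c>0$ with the following property. If $R\ge1$, $T\le c/R$, $f_0\ge0$ and $\n{f_0}_{\cL}\le R$, then \eqref{major} has a solution $F\ge0$ with
\[
\n{w_1F}_{L_v^mL_x^q}\le2\n{w_1f_0}_{L_v^mL_x^q},\qquad m\in\{1,2\},\quad1\le q\le\infty,
\]
and $f_0\mapsto F$ is Lipschitz in each of these norms. Equation \eqref{B} has a solution $f\in\mathcal C_F$, unique among solutions with $\ol f\in\cL$. If $g$ is as in \eqref{comp} and $\n{\ol g}_{\cL}\le4R$, then
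\begin{equation}\label{stab}
\n{\ol{f-g}}_{(q)}\le2\n{f_0-g_0}_{(q)}+2\n{\cI F_{\rm err}}_{(q)}
\end{equation}
whenever the left side is finite.
\end{lemma}

\begin{proof}
Lemma \ref{gain}(1) and Minkowski's inequality give, for $\frac12\le a\le1$,
\begin{equation}\label{bgain}
\n{w_a\cI Q^+(f,g)}_{L_v^mL_x^q}\lesssim T\n{\ol f}_{\cL}\n{w_a\ol g}_{L_v^mL_x^q}.
\end{equation}
Picard iteration then yields $F$ and its bounds. Since $|u-v|\lesssim\lra u\lra v$, we also have $\n{F\,\cI A[g]}_{(q)}\lesssim T\n F_{\cL}\n{\ol g}_{(q)}$. By \eqref{contr}, $\cT$ is a contraction in the norm $\n{\ol f}_{(\infty)}$. By \eqref{comp} we obtain \eqref{stab}, and uniqueness on successive short intervals.
\end{proof}

\subsection{Data with at Least Half a Derivative}
The kinetic Strichartz estimates \cite{CP} include $\n{SW}_{L_{t,x}^{8/3}L_v^{8/5}}\lesssim\n W_{L^2}$. Applied to $|W|^{r/2}$, this gives $\n{SW}_{L_{t,x}^{4r/3}L_v^{4r/5}}\lesssim\n W_{L^r}$. Factoring $\n{W(\cdot,v)}_{L^r}^{1-m/r}$ out of $W$ and using H\"older's inequality in $v$, we get
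\begin{equation}\label{str}
\n{SW}_{L_{t,x}^{4r/3}L_v^q}\lesssim\n W_{L_v^mL_x^r},\qquad m\le r<\infty,\quad\frac1q=\frac1m+\frac1{4r}\le1.
\end{equation}
Set
\[
\cK=L_{t,x}^4L_v^{12/7},\qquad\cS=L_{t,x}^{8/3}L_v^{8/5},\qquad\cS'=L_{t,x}^{8/5}L_v^{8/3}.
\]
Two cases of \eqref{str} are
\begin{equation}\label{str2}
\n{SW}_{\cK}\lesssim\n W_{L_v^2L_x^3},\qquad\n{SW}_{L_{t,x}^2L_v^1}\lesssim\n W_{L_v^{6/5}L_x^{3/2}}.
\end{equation}
The cases $(m,r)=(2,2)$, $(3,3)$, $(\frac65,\frac32)$ have the dual forms
\begin{equation}\label{dual}
\n{\cI G}_{L^2}\lesssim\n G_{\cS'},\quad\n{\cI G}_{L^{3/2}}\lesssim\n G_{L_{t,x}^{4/3}L_v^{12/7}},\quad\n{\cI\psi}_{L_v^6L_x^3}\lesssim\n\psi_{L_{t,x}^2},
\end{equation}
where $\psi=\psi(t,x)$.

\begin{lemma}
For $\frac12\le a\le1$ and $\frac32\le m\le2$,
\begin{align}
\n{w_aQ^+(f,g)}_{\cS'}&\lesssim\n{w_af}_{\cK}\n{w_ag}_{\cS},\label{G1}\\
\n{w_aQ^+(f,SW)}_{\cS'}&\lesssim\n{w_af}_{\cK}\n{w_aW}_{L_v^mL_x^2},\label{G2}\\
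\n{w_{1/2}S(FW)}_{L_{t,x}^2L_v^1}&\lesssim\n{w_{3/4}SF}_{\cK}\n{\lra v^{-1}W}_{L_v^6L_x^3}.\label{loss}
\end{align}
\end{lemma}

\begin{proof}
The first two bounds follow from Lemma \ref{gain}(2), H\"older's inequality in $(t,x)$, and \eqref{str} with $r=2$. For the third, use H\"older's inequality and bound $w_{-1/4}SW$ in $L_{t,x}^4L_v^{12/5}$ by \eqref{str} with $m=r=3$.
\end{proof}

\begin{proposition}\label{critical}
Let $\frac12\le s<1$, and let $\eta>0$ be small. If $T$ is small enough, and also the radius of $\cU$ when $s=\frac12$, then for every $f_0\in\cU$ equation \eqref{major} has a solution $F\ge0$ with
\[
\n{w_{3/4}SF}_{\cK}\le\eta,\qquad\n F_{X^s_{3/4}}\le2R.
\]
The map $f_0\mapsto F$ is Lipschitz into $X_{3/4}^s$. The iterates $\cT^n0$ converge in distributions to a solution $f\in\mathcal C_F$, which is unique among solutions with $w_{3/4}\ol f\in L_v^2(L_x^2\cap L_x^3)$. Two such solutions with data in $\cU$ satisfy
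\begin{equation}\label{Astab}
\n{A[f-g](\cdot,\cdot,v)}_{L_{t,x}^2}\lesssim\lra v\n{f_0-g_0}_{X^0}.
\end{equation}
\end{proposition}

\begin{proof}
With $w=w_{3/4}$, put
\[
[F]=\n{wSF}_{\cK}+\n{wSF}_{\cS}+\Big(\int\n{wS\delta_hF}_{\cS}^2\frac{dh}{|h|^4}\Big)^{1/2}\lesssim\n F_{X_{3/4}^{1/2}}.
\]
Since $\delta_h\cB(F,G)=\cB(F_h,\delta_hG)+\cB(G,\delta_hF)$, estimates \eqref{dual} and \eqref{G1} give
\[
\n{\cB(F,G)}_{X_{3/4}^{1/2}}\lesssim[F][G],\qquad\n{\cB(F,G)}_{X_{3/4}^s}\lesssim[F]\n G_{X_{3/4}^s}+[G]\n F_{X_{3/4}^s}.
\]
If $[f_0]\le\eta/2$, the Picard iterates for \eqref{major} therefore obey $[F_n]\le\eta$ and $\n{F_n}_{X^s_{3/4}}\le2R$, and converge in $X_{3/4}^{1/2}$. The same bounds give Lipschitz dependence, first in $X_{3/4}^{1/2}$ and then in $X_{3/4}^s$.

For fixed $f_0$, dominated convergence gives $[f_0]\to0$ as $T\to0$. This provides the required smallness when $s=\frac12$. For $s>\frac12$, let $f_0'$ be the part of $f_0$ with $|v|,|\xi|\le n$. Then $[f_0-f_0']\to0$ as $n\to\infty$, uniformly on $\cU$, while $[f_0']\le C_nRT^{1/4}$ by the Bernstein and H\"older inequalities.

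Let $\n f_{\cY}$ be the norm of $w_{1/2}f$ in $L_{t,x}^2L_v^1+L_{t,x}^2L_v^{6/5}$. By \eqref{str} with $m=r=\frac32$, the second bound in \eqref{dual}, and Lemma \ref{gain}(3),
\[
\n{S\cI Q^+(f,z)}_{\cY}\lesssim\n{w_{1/2}f}_{\cK}\n z_{\cY}.
\]
Also $|A[z]|\le\lra v\psi$ with $\n\psi_{L_{t,x}^2}\lesssim\n z_{\cY}$. So \eqref{loss} and \eqref{dual} give
\[
\n{S(F\,\cI A[z])}_{\cY}\lesssim\n{w_{3/4}SF}_{\cK}\n z_{\cY}.
\]
By \eqref{contr}, $\cT$ is a contraction on the closed subset $\mathcal C_F$ of $\cY$. By \eqref{comp}, $\n{f-g}_{\cY}\lesssim\n{f_0-g_0}_{X^0}$, which implies \eqref{Astab}. For uniqueness, split $[0,T]$ into finitely many intervals on which $w_{3/4}S\ol f$ and $w_{3/4}S\ol g$ are small in $\cK$, and use \eqref{comp} on each in turn.
\end{proof}

For $s<\frac12$, estimate \eqref{Astab} holds on $\cU$ by \eqref{stab} with $q=2$.

\section{Regularity of the Collision Frequency via an Iterative Scheme}\label{S3}

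We measure velocity averages by
\[
\n f_{\cH}=\n{\lra v^3f}_{L_{t,x}^2H_v^{-2}}\lesssim\n{\lra v^3f}_{L_{t,x}^2L_v^1},\qquad N_\beta(f)=\n{|\nabla_x|^\beta f}_{\cH}.
\]
The function $u\mapsto|u-v|\lra u^{-3}$ has $H^2$ norm $O(\lra v)$. Hence
\begin{equation}\label{AH}
|A[f](t,x,v)|\lesssim\lra v\,\n{\lra\cdot^3f(t,x,\cdot)}_{H^{-2}}.
\end{equation}
The symbol of $-L_\ell$ is comparable to $\min(1,\ell^2|\xi|^2)$. Thus, for $0<\beta<2$,
\begin{equation}\label{LP}
N_\beta(f)^2\sim\int_0^\infty\ell^{-2\beta}\n{L_\ell f}_{\cH}^2\frac{d\ell}\ell\sim\int_0^\infty\ell^{-2\beta}\n{P_\ell L_\ell f}_{\cH}^2\frac{d\ell}\ell.
\end{equation}

\begin{proposition}\label{freq}
Let $0<s<1$. Take $\eta$ small in terms of $s,R$ if $s\ge\frac12$, and $RT$ small in terms of $s$ if $s<\frac12$. Then $N_{s+1/2}(f)$ is bounded uniformly over the solutions with data in $\cU$.
\end{proposition}

\subsection{Velocity Averaging with Absorption}
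We use the commutator method of Jabin, Lin and Tadmor \cite{JLT} and Ars\'enio and Lerner \cite{AL}. The additional observation is that the multiplier is bounded on $L_v^2$ with the weight $A[f]$. This lets us control the absorption by its own dissipation.

\begin{lemma}\label{average}
Let $A=A[f]$, where $f\ge0$ and $\int\lra uf\,du\in L^2_{t,x}$. Let $g$ be the mild solution of
\[
(\partial_t+v\cdot\nabla_x+A)g=G,\qquad g(0)=g_0,
\]
with $g_0$ and $G$ of either sign. Put $U=|g_0|+\cI G$, and suppose that $\cI(L_\ell A)\le1$ wherever $U\ne0$. Then
\[
\n{P_\ell g}_{L_{t,x}^2H_v^{-2}}\lesssim\ell^{1/2}\big(\n{g_0}_{L^2}+\n G_{\cS'}\big)
\]
with an absolute constant. The same holds with $L_t^1L_{x,v}^2$ in place of $\cS'$.
\end{lemma}

\begin{proof}
Let $J$ be the sum of the two norms on the right. By \eqref{dual} or Minkowski's inequality, $\n U_{L^2}\lesssim J$. Duhamel's formula gives $\ol g\le U$ and $\cI(Ag)\le U$. Together with the hypothesis, this yields
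\begin{equation}\label{diss}
\iiint(A+|L_\ell A|)|g|^2\,dtdxdv\le2\n U_{L^2}^2.
\end{equation}
We may assume $G,Ag\in L^2_{t,x,v}$. Indeed, keep only the characteristics on which $|x|+|v|+U+\cI(A^2)\le n$, replace $G$ by $G1_{|G|\le n}$, and let $n\to\infty$ at the end.

Choose an even $k\in C_c^\infty(B(0,1))$ with $k\ge0$, $\int k=1$ and $\hat k\ge0$. Let $M$ be the Fourier multiplier in $(x,v)$ with symbol $m=\hat k(\ell\xi)\,\ell\xi\cdot\zeta/\lra\zeta$. Both $m$ and $\xi\cdot\nabla_\zeta m$ are bounded, and
\[
\xi\cdot\nabla_\zeta m\ge\ell|\xi|^2\hat k(\ell\xi)\lra\zeta^{-3}\ge0.
\]
Moreover $\hat k\ge\cos1$ on the unit ball. Differentiating $\lra{Mg,g}$ in time, we find
\begin{equation}\label{comm}
\ell^{-1}\n{P_\ell g}^2_{L_{t,x}^2H_v^{-2}}\lesssim\n U_{L^2}^2+\iiint|G||Mg|+\iiint A|g||Mg|.
\end{equation}

Write $M=\sum_jK_jR_j$. Here $K_j$ is convolution in $x$ with a kernel bounded by $C\ell^{-3}1_{|x|<\ell}$, and $R_j$ is the Calder\'on--Zygmund operator in $v$ with symbol $\zeta_j/\lra\zeta$. Thus $M$ is bounded on $\cS$ and on $L_t^\infty L^2$. The norm of $g$ in these spaces is $O(\n U_{L^2})$, so the second term in \eqref{comm} is $O(J^2)$.

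Such operators are also bounded on $L^2(\R^3,|v|^\gamma dv)$ for $|\gamma|<3$ \cite{St}. By translation, $R_j$ is bounded on $L^2(|v-u|dv)$ uniformly in $u$. Integrating against $f(t,x,u)du$, we see that it is bounded on $L^2(A(t,x,v)dv)$ uniformly in $(t,x)$. Consequently
\[
\iiint A|Mg|^2\lesssim\av\iiint A|g_{-h}|^2=\iiint(A+L_\ell A)|g|^2.
\]
By the Cauchy--Schwarz inequality and \eqref{diss}, the last term in \eqref{comm} is also $O(J^2)$.
\end{proof}

\subsection{Proof of Proposition \ref{freq} for $s\ge\frac12$}
We find bounds that $\cT$ preserves. Let $f\in\mathcal C_F$, $A=A[f]$ and $G=Q^+(f,f)$. For $s'\in\{\frac12,s\}$, set
\[
\omega(h)=\n{\delta_hf_0}_{X^0_{1/2}}+\n{w_{1/2}\delta_hG}_{\cS'},\qquad\Omega_{s'}(f)^2=\int\omega(h)^2\frac{dh}{|h|^{3+2s'}}.
\]
Assume that $\Omega_{s'}$, $N_1$ and $N_\alpha$, evaluated at $f$, are finite. We claim that
\begin{align}
\Omega_{s'}(\cT f)&\le C\big(R+\eta\Omega_{s'}+\eta RN_1^{s'}\big),\label{i1}\\
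N_1(\cT f)&\le C\big((1+N_1^{1/2})\Omega_{1/2}+\eta N_1\big),\label{i2}\\
N_\alpha(\cT f)&\le C\big((1+N_1^{1/2})\Omega_s+RN_1^\alpha+\eta N_\alpha\big),\label{i3}
\end{align}
where $C$ depends only on $s$.

\textbf{1. Pointwise bounds for $\Pi$.}
Let $\mathcal M$ be the Hardy--Littlewood maximal operator in $x$, and put
\[
D=\big(\mathcal M[(\cI\nabla_xA)^2]\big)^{1/2},\qquad d_\ell=\min(1,\ell D),\qquad\pi_h=\sup_{0\le\tau\le t\le T}|\delta_h\Pi(\tau,t)|.
\]
By \eqref{AH}, \eqref{dual} and the maximal theorem,
\begin{equation}\label{D}
\n{\lra v^{-1}D}_{L_v^6L_x^3}\lesssim N_1.
\end{equation}
The fundamental theorem of calculus gives $\av(\cI\delta_hA)^2\le\ell^2D^2$. On $y\ge0$, the function $e^{-y}$ takes values in $[0,1]$ and its first two derivatives are bounded by $1$. Taylor's formula therefore gives
\begin{equation}\label{Pi}
\av\pi_h^2\le d_\ell^2,\qquad|L_\ell\Pi(\tau,t)|\le\cI(L_\ell A)+d_\ell^2.
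\end{equation}
Write \eqref{map} as $(\cT f)^\#(t)=\int_{[0,t]}\Pi(\tau,t)\,d\mu(\tau)$, where $\mu$ consists of a mass $f_0$ at $\tau=0$ and the density $G^\#$. Its total mass is at most $F$. The total variation of $\delta_h\mu$ is $U_h=|\delta_hf_0|+\cI\delta_hG$, and $\n{U_h}_{X^0_{1/2}}\lesssim\omega(h)$ by \eqref{dual}.

\textbf{2. The gain term.}
Put $\tilde f=\cT f$. Then $\ol{\delta_h\tilde f}\le U_h+F\pi_h$ and $\delta_hQ^+(\tilde f,\tilde f)=Q^+(\tilde f+\tilde f_h,\delta_h\tilde f)$. Let $\frac1m=\frac12+\frac{s'}6$. By \eqref{G2},
\[
\n{w_{1/2}\delta_hQ^+(\tilde f,\tilde f)}_{\cS'}\lesssim\eta\,\omega(h)+\eta\n{w_{1/2}F\pi_h}_{L_v^mL_x^2}.
\]
By \eqref{Pi}, $\int\pi_h^2|h|^{-3-2s'}dh\lesssim D^{2s'}$. Since $m\le2$, the Minkowski, H\"older and Sobolev inequalities and \eqref{D} give
\[
\Big(\int\n{w_{1/2}F\pi_h}^2_{L_v^mL_x^2}\frac{dh}{|h|^{3+2s'}}\Big)^{1/2}\lesssim\n{w_{1/2}FD^{s'}}_{L_v^mL_x^2}\lesssim RN_1^{s'}.
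\]
This proves \eqref{i1}.

\textbf{3. The velocity averages.}
The product rule for differences reads
\[
L_\ell\tilde f^\#=\int\Pi\,d(L_\ell\mu)+\int L_\ell\Pi\,d\mu+\av\int\delta_h\Pi\,d(\delta_h\mu).
\]
Let $g_\ell^\#$ be the first term multiplied by $1_{\ell D\le1}$. On that set $\cI(L_\ell A)\le1$, so Lemma \ref{average} applies to $\lra v^3g_\ell$. With $\omega_\ell=(\av\omega^2)^{1/2}$, it gives
\[
\n{P_\ell g_\ell}_{\cH}\lesssim\ell^{1/2}\omega_\ell.
\]
Put $V_\ell=(\av U_h^2)^{1/2}$. By \eqref{Pi}, and since $d_\ell=1$ where $\ell D>1$,
\[
\ol{L_\ell\tilde f-g_\ell}\le2d_\ell V_\ell+F\,\cI(L_\ell A)+Fd_\ell^2.
\]
We estimate these three terms in the norm $\n W_*=\n{\lra v^3SW}_{L_{t,x}^2L_v^1}$. The Gaussian weights absorb all powers of $\lra v$ and allow us to lower the exponent in $v$.

Since $d_\ell\le(\ell D)^{1/2}$, estimates \eqref{str2} and \eqref{D} give
\[
\n{d_\ell V_\ell}_*\lesssim\ell^{1/2}\n{\lra v^3D^{1/2}V_\ell}_{L_v^{6/5}L_x^{3/2}}\lesssim\ell^{1/2}N_1^{1/2}\omega_\ell.
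\]
By \eqref{loss}, \eqref{AH} and \eqref{dual},
\[
\n{F\,\cI(L_\ell A)}_*\lesssim\eta\n{L_\ell f}_{\cH}.
\]
For $\beta\in\{1,\alpha\}$, Minkowski's inequality gives
\[
\Big(\int_0^\infty\ell^{-2\beta}\n{Fd_\ell^2}_*^2\frac{d\ell}\ell\Big)^{1/2}\lesssim\n{FD^\beta}_*.
\]
For $\beta=1$ this is $O(\eta N_1)$ by \eqref{loss}. For $\beta=\alpha$ it is $O(RN_1^\alpha)$ by \eqref{str2}, because $\frac1p+\frac\alpha3=\frac23$ and $\frac12+\frac\alpha6<\frac56$. Inserting these bounds in \eqref{LP} proves \eqref{i2} and \eqref{i3}.

\textbf{4. Iteration.}
Let $K_1=3CR$. Choose $K_2\ge1$ with $K_2\ge2C(1+K_2^{1/2})K_1$, and put $K_3=K_2+2CRK_2^\alpha$. If $\eta\le\min(1/(3C),1/K_2)$, then \eqref{i1}--\eqref{i3} show that $\cT$ preserves
\[
\Omega_{1/2},\Omega_s\le K_1,\qquad N_1\le K_2,\qquad N_\alpha\le K_3.
\]
These bounds hold for $f=0$, hence for every $\cT^n0$. Lower semicontinuity gives $N_\alpha(f)\le K_3$ for the solution.\qed

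\subsection{Proof of Proposition \ref{freq} for $s<\frac12$}
The difference $z=\delta_hf$ solves
\[
(\partial_t+v\cdot\nabla_x+A[f])z-Q^+(f+f_h,z)=-f_hA[z].
\]
By \eqref{bgain}, the linear operator on the left is inverted by a Neumann series. Write $z=z_1+z_2$, where $z_1$ has datum $\delta_hf_0$ and no source, and $z_2$ has zero datum and source $-f_hA[z]$. Then
\[
\n{\ol{z_1}}_{X^0}\lesssim\n{\delta_hf_0}_{X^0},\qquad\n{z_2}_{\cH}\lesssim T^{1/2}\n{\ol{z_2}}_{(2)}\lesssim RT\n z_{\cH},
\]
where the last step uses \eqref{AH}. Since $A[f]\lesssim R\lra v$, the function $\lra v^3(\partial_t+v\cdot\nabla_x)z_1$ has $L_t^1L^2$ norm $O(\n{\delta_hf_0}_{X^0})$. Applying Lemma \ref{average} with zero absorption to $\lra v^3z_1$, and averaging in $h$, we get
\begin{equation}\label{low}
\n{P_\ell L_\ell f}_{\cH}^2\lesssim\ell\,\av\n{\delta_hf_0}_{X^0}^2+(RT)^2\av\n{\delta_hf}_{\cH}^2.
\end{equation}
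The same lemma applied to $\lra v^3P_\ell f$ shows that $N_{1/2}(f)<\infty$, because $\lra v^3Q^\pm(f,f)\in L^2_{t,x,v}$.

Integrate \eqref{low} against $\varpi(\ell)\,d\ell/\ell$, where $\varpi(\ell)=\min(\ell^{-2\alpha},n\ell^{-1})$. Since $1<2\alpha<2$, the integrals of $\n{P_\ell L_\ell f}^2_{\cH}$ and $\av\n{\delta_hf}^2_{\cH}$ are both comparable, uniformly in $n$, to the finite quantity $\n{\varpi(|\nabla_x|^{-1})^{1/2}f}_{\cH}^2$. For small $RT$ the last term can be absorbed. Letting $n\to\infty$ gives $N_\alpha(f)\lesssim\n{f_0}_{X^s}$.\qed

\section{Sobolev Norm Estimates for the Solution}\label{S4}

Let $f$ be a solution with datum in $\cU$. Let $A=A[f]$, and define $\pi_h$ as above. Constants in this section are uniform on $\cU$. By \eqref{AH} and Proposition \ref{freq}, $\n{A(\cdot,\cdot,v)}_{L_t^2\dot H_x^\alpha}\lesssim\lra v$.

\begin{lemma}\label{surv}
There is $E=E(x,v)\ge0$ such that $\n{E(\cdot,v)}_{L^{2s+1}}^\alpha\lesssim\lra v$ and
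\[
\av\pi_h^2\lesssim\min(1,\ell E)^{2s}\qquad\text{for all }\ell>0.
\]
In particular, $\int\pi_h^2|h|^{-3-2\sigma}dh\lesssim_\sigma E^{2\sigma}$ for $0<\sigma<s$.
\end{lemma}

\begin{proof}
Recall that $\pi_h\le\min(1,\cI\delta_hA)$ and $2s+1=2\alpha$.

If $\alpha<1$, put $Z^2=\int|\delta_hA|^2|h|^{-3-2\alpha}dh$ and $E=(\cI Z)^{1/\alpha}$. Plancherel's theorem gives the bound on $E$, and Minkowski's inequality gives $\av\pi_h^2\lesssim(\ell E)^{2\alpha}$.

If $\alpha=1$, put $E=\mathcal M(\cI\nabla_xA)$. Then $\av\pi_h^2\le\av\pi_h\le\ell E$.

If $\alpha>1$, put
\[
\rho_h=\delta_hA-h\cdot\nabla_xA,\qquad Z^2=\int\rho_h^2\frac{dh}{|h|^{3+2\alpha}},\qquad E=(\cI Z)^{1/\alpha}.
\]
As in the first case, $E$ has the stated bound and $\av(\cI\rho_h)^2\lesssim(\ell E)^{2\alpha}$. Since $A_h\ge0$, we have $(-h\cdot\nabla_xA)_+\le A+|\rho_h|$. Averaging gives $\ell|\nabla_xA|\lesssim A+\ell^\alpha Z$ for every $\ell$. Hence
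\[
|\nabla_xA|\lesssim A^{1-1/\alpha}Z^{1/\alpha},
\]
a pointwise interpolation inequality of a classical type (compare \cite{MS}). For $\Phi=\int_\tau^tA^\#$, H\"older's inequality now gives $|\nabla_x\Phi|\lesssim(1+\Phi)E$. If $|h|<\ell$ and $\ell E$ is below a small constant, then $|h\cdot\nabla_x\Phi|\le(1+\Phi)/2$, and
\begin{align*}
|\delta_he^{-\Phi}|&\le\cI\rho_h+\big|e^{-(\Phi+h\cdot\nabla_x\Phi)_+}-e^{-\Phi}\big|\\
&\lesssim\cI\rho_h+\ell E(1+\Phi)e^{-\Phi/2}\lesssim\cI\rho_h+\ell E,
\end{align*}
uniformly in $\tau,t$. Otherwise we use $\pi_h\le1$. Thus $\av\pi_h^2\lesssim\min(1,\ell E)^2$.

In each case the exponent obtained is at least $2s$.
\end{proof}

\begin{proof}[\textbf{Proof of the bounds and continuity in Theorem \ref{T2}}]
By \eqref{bgain} if $s<\frac12$, and by \eqref{dual} and \eqref{G2} otherwise, we may assume
\begin{equation}\label{absorb}
\n{\cI Q^+(f,z)}_{X_{1/2}^0}\le\tfrac14\n{\ol z}_{X_{1/2}^0}
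\end{equation}
for our solutions $f$ and their translates. From \eqref{map},
\[
\ol{\delta_hf}\le|\delta_hf_0|+\cI Q^+(f+f_h,\delta_hf)+F\pi_h,
\]
and therefore
\begin{equation}\label{diff}
\n{\ol{\delta_hf}}_{X_{1/2}^0}\le2\n{\delta_hf_0}_{X^0}+2\n{F\pi_h}_{X_{1/2}^0}.
\end{equation}
The definition of $\sigma_*$ says exactly that
\[
\frac1p+\frac{\sigma_*}{2s+1}=\frac12.
\]
Lemma \ref{surv} and H\"older's inequality thus give, for any $W=W(x,v)$,
\begin{equation}\label{mult}
\int\n{W\pi_h}^2_{X_{1/2}^0}\frac{dh}{|h|^{3+2\sigma_*}}\lesssim\n{WE^{\sigma_*}}^2_{X_{1/2}^0}\lesssim\n{w_{3/4}W}^2_{L_v^2L_x^p}.
\end{equation}
Taking $W=F$ and using \eqref{diff} proves the bound in $X_{1/2}^{\sigma_*}$. In \eqref{diff} the supremum in time is inside the norm, and $f^\#$ is continuous in $t$ for almost every $(x,v)$. Dominated convergence and the strong continuity of free transport give $f\in C([0,T];X_{1/2}^{\sigma_*})$.

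Let $g$ be a second solution, and $\ve=\n{f_0-g_0}_{X^0}$. Since $\ol{f-g}\le\ol f+\ol g$, the last term in \eqref{comp} may be replaced by
\[
(\ol f+\ol g)\min(1,\cI A[f-g])\le(\ol f+\ol g)(\cI A[f-g])^{2s/3}.
\]
By \eqref{absorb}, \eqref{Astab} and H\"older's inequality, $\n{\ol{f-g}}_{X_{1/2}^0}\lesssim\ve+\ve^{2s/3}$. Interpolation with the bound in $X_{1/2}^{\sigma_*}$ proves (1).

Finally, let $f_{0,n}\to f_0$ in $\cU$. The majorants satisfy $w_{3/4}F_n\to w_{3/4}F$ in $L_v^2L_x^p$. Fix $W\in C_c^\infty$ and $\sigma_*<\sigma<s$. Apply \eqref{mult} to $F_n-W$, and Lemma \ref{surv} with exponent $\sigma$ to the term containing $W$. For $\ell\le1$, this gives
\[
\int_{|h|<\ell}\n{\ol{\delta_hf_n}}^2_{X_{1/2}^0}\frac{dh}{|h|^{3+2\sigma_*}}\lesssim\n{w_{3/4}(F_n-W)}^2_{L_v^2L_x^p}+C_W\ell^{2(\sigma-\sigma_*)}.
\]
The same holds for $f$. Choosing $W$ close to $F$, and then $\ell$ small, makes these integrals arbitrarily small for all large $n$. The corresponding integral for $f_n-f$ over $|h|\ge\ell$ tends to zero by the previous paragraph. Hence $f_n\to f$ in $C([0,T];X_{1/2}^{\sigma_*})$.
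\end{proof}

\section{Approximate Solutions and Error Estimates}\label{S5}

In this section the data are nonnegative and in $C_c^\infty$, and the solutions are those of Lemma \ref{bounded}, with $T=c/R$. For such a solution $g$, estimate \eqref{stab} applied to translates shows that $A[g]$ is Lipschitz in $(x,v)$ for bounded $v$, uniformly in $t$. Define
\[
\Phi_g(t,x)=\int_0^tA[g](\tau,x,0)\,d\tau.
\]
In any dimension, $\chi$ denotes a smooth radial function with $1_{B(0,1/2)}\le\chi\le1_{B(0,1)}$. The orthogonal projection onto $v^\perp$ is $P_v^\perp$.

\subsection{The Slow Packet}
Let $\chi_\nu(v)=\nu^{-3/2}\chi(v/\nu)/\n\chi_{L^2}$.

\begin{lemma}\label{probe}
Let $\n{g_0}_{\cL}<R$ and $0\le\phi\in C_c^\infty(\R^3)$. Let $g$ and $f_\nu$ be the solutions with data $g_0$ and $g_0+\phi(x)\chi_\nu(v)$. As $\nu\to0$,
\[
\int f_\nu^\#(t,x,v)\chi_\nu(v)\,dv\longrightarrow\phi(x)e^{-\Phi_g(t,x)}
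\]
in $L^\infty_x$, uniformly in $t\in[0,T]$. The $H_x^\sigma$ norm of the left side is at most $\n{f_\nu(t)}_{L_v^2H_x^\sigma}$.
\end{lemma}

\begin{proof}
We have $\n{\phi\chi_\nu}_{\cL}=O(\nu^{3/2})$. By \eqref{stab} and the Lipschitz property, $A[f_\nu]^\#=A[g](t,x,0)+O(\nu)$ for $|v|\le\nu$. Also $w_1\ol{f_\nu}$ is bounded in $L_v^2L_x^\infty$, so $Q^+(f_\nu,f_\nu)$ is bounded uniformly in $\nu$ by Lemma \ref{gain}(1). Thus \eqref{map} gives
\[
f_\nu^\#=\phi\chi_\nu e^{-\Phi_g+O(\nu)}+O(1)\qquad\text{for }|v|\le\nu.
\]
The limit follows from $\int\chi_\nu^2=1$ and $\int\chi_\nu\to0$. The last assertion is the Cauchy--Schwarz inequality.
\end{proof}

\subsection{Thin Beams}
Let $\beta=\beta(v)\ge0$ be supported in $1\le|v|\le2$, and suppose that for every line $L$ through the origin and every $d>0$,
\begin{equation}\label{nonconc}
\int_{\operatorname{dist}(v,L)\le d}\beta\,dv\le C_0d.
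\end{equation}

\begin{lemma}\label{beam}
Let $0\le b(x,v)\le\beta(v)1_{|P_v^\perp x|\le\rho}$, where $\rho\le1$, and let $\n{g_0}_{\cL}+\n b_{\cL}<R$. Let $g$ and $\tilde g$ be the solutions with data $g_0$ and $g_0+b$. Define $\fb^\#=b\exp(-\int_0^tA[g]^\#)$. Then
\[
\n{\ol{\tilde g-g-\fb}}_{(\infty)}\le C(g_0,C_0)\rho^{1/2}.
\]
\end{lemma}

\begin{proof}
The approximate solution $g+\fb$ has error
\[
F_{\rm err}=(g+\fb)A[\fb]-Q^+(\fb,2g+\fb).
\]
By \eqref{stab}, it is enough to bound $\n{\cI F_{\rm err}}_{(\infty)}$. We have $\fb\le\beta(v)1_{|P_v^\perp x|\le\rho}$ for all $t$, and $2g+\fb\le\Gamma(v):=2\n{\ol g(\cdot,v)}_{L^\infty}+\beta(v)$. A particle of velocity $v$ spends time at most
\[
\tau(u,v)=\min(1,2\rho/|P_u^\perp v|)
\]
in the cylinder $|P_u^\perp x|\le\rho$.

For the loss term, note that $|P_u^\perp v|=|v|\operatorname{dist}(u,\R v)/|u|$. Splitting at $\operatorname{dist}(u,\R v)=(\rho/|v|)^{1/2}$ and using \eqref{nonconc} gives
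\[
\cI A[\fb]\lesssim\lra v\int\beta(u)\tau(u,v)\,du\lesssim\lra v(\rho/|v|)^{1/2}.
\]
This suffices, since $w_1\ol g\in L_v^2L_x^\infty$ implies $\int w_{1/2}\lra v|v|^{-1/2}\Gamma\,dv\le C(g_0,C_0)$.

For the gain term, use the representation in Appendix \ref{App}. For fixed $v^*,u^*$, the velocity $v$ runs over a sphere $\Sigma$ of radius $\varrho=|v^*-u^*|/2$, with measure $\varrho^{-1}dS$. The part of $\Sigma$ within distance $d$ of a line has area $O(\varrho d)$. This is trivial for $d\ge\varrho$, and otherwise that part is covered by $O(\varrho/d)$ balls of radius $2d$. Taking $d=\rho^{1/2}$, we get
\[
\varrho^{-1}\int_\Sigma\tau(v^*,v)\,dS(v)\lesssim\rho^{1/2}(1+\varrho).
\]
Since $w_{1/2}(v)\le w_{1/2}(v^*)w_{1/2}(u^*)$, the gain term contributes at most $C\rho^{1/2}\n\beta_{L^1}\n{w_1\Gamma}_{L^1}$.
\end{proof}

\subsection{Construction of the Oscillation}
Let $0<r<\frac12$, $\la r\ge1$ and $0<\kappa\le1$. Put
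\[
\theta=\frac\kappa{\la r},\qquad\beta_\theta(v)=\theta^{-1}\chi(v_1/\theta)\chi(2|v|-3),
\]
and let $\beta_1$ be the same function with $\theta=1$. Then $\int\beta_\theta\sim1$. Condition \eqref{nonconc} holds uniformly in $\theta\le1$, because on each plane $v_1=\mathrm{const}$ the relevant set lies in a strip of width $2d$ and bounded length. Fix a smooth $\psi:\R\to[0,1]$ equal to $0$ on $(-\infty,\frac12]$ and to $1$ on $[1,\infty)$. Define
\begin{align*}
b&=\beta_\theta(v)\chi(x/8)\chi(P_v^\perp x/r)\big(1+\cos(\la e_1\cdot P_v^\perp x)\big),\\
b'&=\beta_1(v)\chi(x/8)\,\psi\big(\ln|P_v^\perp x|/\ln r\big).
\end{align*}
The beams $b$ produce the oscillation. The beams $b'$ are a logarithmic version of those in \cite{CGSZ}, and only absorb. Both are nonnegative, smooth, and supported in a fixed compact set. Direct integration, and interpolation between $L^2_x$ and $H^1_x$, give
\begin{equation}\label{sizes}
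\n b_{\cL}+\n{b'}_{\cL}\lesssim1,\qquad\n b_{X^s}\lesssim\kappa^{-1/2}r^{3/2}\la^{s+1/2},\qquad\n{b'}_{X^1}\lesssim|\ln r|^{-1/2}.
\end{equation}

\begin{lemma}\label{phase}
Let $\ve,\ve'\ge0$ and $\n{g_0}_{\cL}+\n{\ve b+\ve'b'}_{\cL}<R$. The solution $\tilde g$ with datum $g_0+\ve b+\ve'b'$ satisfies, for $|x|\le r/2$ and $t\le T$,
\[
\Phi_{\tilde g}(t,x)=c_0(t)+\ve c_1(t)\big(1+\cos\la x_1+\vartheta(t,x)\big)+\ve'c_2(t)+O(r^{1/4}).
\]
Here $c_0,c_1,c_2,\vartheta$ do not depend on $\ve,\ve'$. They obey $|\vartheta|\le\kappa$, $0\le c_0\lesssim1$ and $c_1\sim c_2\sim t$, with absolute constants. The constant in $O(r^{1/4})$ depends only on $g_0,\ve,\ve'$.
\end{lemma}

\begin{proof}
Lemma \ref{beam} with $\rho=r^{1/2}$ gives
\[
\Phi_{\tilde g}=\Phi_g+2\pi\int_0^t\!\int|u|(\ve b+\ve'b')(x-\tau u,u)\gamma(\tau,x,u)\,dud\tau+O(r^{1/4}),
\]
where $\gamma=\exp(-\int_0^\tau A[g](\tau',x-(\tau-\tau')u,u)\,d\tau')\sim1$. Setting $x=0$ in $\Phi_g$ and $\gamma$ costs $O(r)$. For $|x|\le r/2$, all the spatial cutoffs equal $1$ at $(x-\tau u,u)$. On the support of $\beta_\theta$,
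\[
|\la e_1\cdot P_u^\perp(x-\tau u)-\la x_1|\le\la|u_1||x|\le\kappa.
\]
The formula follows with $c_0=\Phi_g(t,0)$ and $c_1=2\pi\int_0^t\int|u|\beta_\theta\gamma(\tau,0,u)\,dud\tau$. The coefficient $c_2$ is the same integral with $\beta_1$.
\end{proof}

\section{Proof of Ill-posedness}\label{S6}

We first record a form of the weak--strong uniqueness principle of Lions \cite{Li}.

\begin{lemma}\label{ws}
Let $f$ be a solution with $\sup_{t,x}\int\lra v^3f\,dv<\infty$ and $\sup_t\iint\lra v^2f<\infty$. Then $f$ is the unique physical solution with its datum.
\end{lemma}

\begin{proof}
The hypotheses make $\lra v^2Q^\pm(f,f)$ integrable, so $f$ conserves $\iint\lra v^2f$. Let $g$ be another physical solution, and $m=\min(f,g)$. Along characteristics,
\[
(\partial_t+v\cdot\nabla_x)m\ge Q^+(m,m)-Q^-(m,m)-mA[|f-g|].
\]
All terms on the right are integrable against $\lra v^2$, and the integrals of the first two cancel. Since $|f-g|=f+g-2m$,
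\[
\iint\lra v^2|f-g|(t)\le2\int_0^t\!\iint\lra v^2fA[|f-g|]\lesssim\int_0^t\!\iint\lra v|f-g|.
\]
Gronwall's inequality gives $f=g$.
\end{proof}

The lemma applies to the solutions of Lemma \ref{bounded} whenever
\[
\n{f_0}_Z:=\n{f_0}_{X^s}+\n{f_0}_{\cL}+\n{w_1f_0}_{L^1_{x,v}}<\infty.
\]

\begin{proposition}[Norm inflation and separation]\label{infl}
Let $0<s<1$, $0\le g_0\in C_c^\infty$, $\n{g_0}_{\cL}<R$ and $0<t_0\le T=c/R$. Let $\ve>0$ be small. For all large $\la$ there are $0\le f_0,f_0'\in C_c^\infty$ with
\[
\n{f_0-g_0}_Z+\n{f_0'-g_0}_Z\lesssim\ve,\qquad\n{f_0-f_0'}_{X^1}\lesssim(\ln\la)^{-1/2},
\]
whose solutions satisfy, for $t_0\le t\le T$ and $0\le\sigma\le1$,
\[
\n{f(t)}_{L_v^2H_x^\sigma}\gtrsim\ve^2t\,\la^{\sigma-\sigma_*},\qquad\n{f(t)-f'(t)}_{L_v^2H_x^\sigma}\gtrsim\ve^3t^2\la^{\sigma-\sigma_*}.
\]
\end{proposition}

\begin{proof}
Let $\kappa$ be a small absolute constant. Take $r=\la^{-(2s+1)/3}$, so that $\la r\to\infty$, and
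\[
\phi=\ve r^{s-3/2}\chi(2x/r),\qquad f_0=g_0+\ve b+\phi\chi_\nu,\qquad f_0'=f_0+\ve b'.
\]
The bounds on the data follow from \eqref{sizes} and $\n\phi_{H^s}\lesssim\ve$, once $\nu$ is small in terms of $\la$.

We test against $\varphi=r^{-3/2}\chi(2x/r)\cos\la x_1$, which satisfies $\n\varphi_{H^{-\sigma}}\lesssim\la^{-\sigma}$ for $0\le\sigma\le1$. For $\sigma=1$ this follows by integrating by parts in $x_1$ and using $L^{6/5}\subset H^{-1}$. Interpolation with the trivial case $\sigma=0$ gives the rest.

Let $\tilde g$ be as in Lemma \ref{phase}, with $\ve'\in\{0,\ve\}$. Since $r^s=\la^{-\sigma_*}$,
\[
\int\phi e^{-\Phi_{\tilde g}}\varphi\,dx=\ve\la^{-\sigma_*}\big(e^{-\ve'c_2}J+O(r^{1/4})\big),
\]
where
\[
J=e^{-c_0-\ve c_1}\int\chi(2y)^2e^{-\ve c_1(\cos(\la ry_1)+\vartheta(t,ry))}\cos(\la ry_1)\,dy
\]
does not depend on $\ve'$. Expanding the exponential and using the Riemann--Lebesgue lemma, we find
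\[
J=-e^{-c_0-\ve c_1}\ve c_1\Big(\frac12\int\chi(2y)^2dy+O(\kappa+\ve)\Big)+o(1)\qquad\text{as }\la\to\infty,
\]
uniformly in $t$. For large $\la$ and $t_0\le t\le T$, we therefore have $|J|\sim\ve t$ and $(1-e^{-\ve c_2})|J|\sim\ve^2t^2$. Now fix $\la$, apply Lemma \ref{probe} to both choices of $\tilde g$, and take $\nu$ small.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T1}}]
For (1), we may assume $\sigma\le1$ and, by density, $g_0\in C_c^\infty$. Apply Proposition \ref{infl} with $\ve$ and $t_0$ small, and let $\la\to\infty$. Uniqueness is Lemma \ref{ws}.

For (2), fix $R\ge1$ and $T=c/R$. Let $\mathcal Z_R$ be the closure, in the norm $Z$, of the nonnegative $C_c^\infty$ functions with $\n{f_0}_{\cL}<R$. It is a complete metric space. For large $n$, put
\[
\mathcal O_n=\Big\{f_0\in\mathcal Z_R:\inf_{1/n\le t\le T}\n{f(t)}_{L_v^2H_x^{\sigma_*+1/n}}>n\Big\},
\]
where infinite norms are allowed. By \eqref{stab}, the map $(f_0,t)\mapsto f(t)$ is continuous into distributions. The norm is thus lower semicontinuous in $(f_0,t)$, and so is its infimum over a compact interval. Hence $\mathcal O_n$ is open. It is dense by Proposition \ref{infl}.

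By Baire's theorem, $\bigcap_n\mathcal O_n$ is dense in $\mathcal Z_R$. For data in this intersection, $f(t)\notin L_v^2H_x^\sigma$ for all $t\in(0,T]$ and $\sigma>\sigma_*$, and Lemma \ref{ws} gives uniqueness. The union over $R$ of these sets is dense in the nonnegative cone of $X^s$.
\end{proof}

\begin{proof}[\textbf{End of the proof of Theorem \ref{T2}}]
By truncation and mollification, every nonempty open subset of $\cU$ contains some $g_0\in C_c^\infty$. For small $\ve$ it also contains the data $f_0,f_0'$ of Proposition \ref{infl}. Their solutions from Lemma \ref{bounded} belong to both uniqueness classes. So they agree with the solutions of Theorem \ref{T2} on a time interval independent of $\la$. Fix $t>0$ in that interval and let $\la\to\infty$. The first lower bound in Proposition \ref{infl} proves (3). The second, with $\sigma=\sigma_*$, completes (2).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{T3}}]
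(1) We rescale a Maxwellian lower bound, obtained by the spreading argument of Pulvirenti and Wennberg \cite{PW}. For $\rho\ge1$ and $0<d\le\frac14$,
\begin{equation}\label{spread}
Q^+(1_{B(0,\rho)},1_{B(0,\rho)})(v)\gtrsim d^5\qquad\text{if }|v|\le\sqrt2(1-d)\rho.
\end{equation}
By scaling it suffices to take $\rho=1$, and we use \eqref{carl}. For $|v|\le\frac12$, integrate over $|y|,|z|\le\frac12$. Otherwise take a unit vector $e\perp v$, and put $y_0=\frac12(-v+|v|e)$ and $z_0=\frac12(-v-|v|e)$. Then $y_0\perp z_0$ and $|v+y_0|=|v+z_0|\le1-d$. Integrating over $|y-y_0|\le d/10$ and $|z-z_0|\le d$ gives \eqref{spread}.

Let $g$ be the solution on $[0,T]$ with a fixed datum $0\le g_0\in C_c^\infty$ equal to $1$ for $|x|\le5$, $|v|\le1$. Put $\rho_0=1$ and $\rho_{n+1}=\sqrt2(1-2^{-n-2})\rho_n$, so that $2^{n/2-1}\le\rho_n\le2^{n/2}$. Since $A[g]\lesssim\lra v$, we can apply \eqref{map} and \eqref{spread} inductively on time intervals of length $2^{-n-1}T$. This gives $g\ge a_n$ on the set
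\[
(1-2^{-n})T\le t\le T,\qquad|x|\le4-\sum_{j=1}^n2^{-j/2},\qquad|v|\le\rho_n,
\]
where $a_0>0$ and $a_{n+1}=c'2^{-6n}a_n^2$ for some $c'>0$. Hence $a_n\ge e^{-C2^n}$, and $g(T,x,v)\ge e^{-K\lra v^2}$ for $|x|\le1$ and some $K$.

Fix $V$ with $aV^2>K$. The function $f=\la V^{-3}g(\la Vt,\la x,v/V)$ solves \eqref{B} and satisfies the hypotheses of Lemma \ref{ws}. Its datum has $X^s$ norm $O_V(\la^{s-1/2})$, while $f(T/(\la V))\notin X_a^0$. Take $\la$ large.

(2) Use Lemma \ref{phase} with $g_0=0$, $\ve=0$, $\ve'=n$, $R\sim n$ and $t_n=c/R$. Then $\Phi_{\tilde g}(t_n,x)\gtrsim1$ for $|x|\le r/2$, provided $r$ is small in terms of $n$. Take
\[
\phi=r^{s-3/2}\chi(2x/r),\qquad f_n(0)=\phi\chi_\nu,\qquad f_n'(0)=\phi\chi_\nu+nb'.
\]
By \eqref{sizes}, we may choose $r$ so that $\n{nb'}_{X^1}\le1/n$. The function $r^{-s-3/2}\chi(2x/r)$ is bounded in $H^{-s}$ by the Sobolev inequality. Its integral against $\phi(1-e^{-\Phi_{\tilde g}(t_n)})$ is bounded below. Lemma \ref{probe}, with $\nu$ small, completes the proof.
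\end{proof}

\appendix
\section{Collision Estimates}\label{App}

Put $y=v^*-v$ and $z=u^*-v$, so that $u=v+y+z$. Carleman's representation is
\begin{equation}\label{carl}
Q^+(f,g)(v)=2\iint f(v+y)g(v+z)\delta(y\cdot z)\,dydz.
\end{equation}
In particular $Q^+$ is symmetric. Let $d\mathfrak m=2\delta(y\cdot z)\,dydzdv$. For fixed $(v,v^*)$, the point $u$ runs over a plane, with measure $2|y|^{-1}dS$. For fixed $(v^*,u^*)$, the antipodal points $v,u$ run over the sphere with diameter $[v^*,u^*]$, with measure $\varrho^{-1}dS$, where $\varrho$ is its radius.

Convolution inequalities for the hard-sphere gain term are well studied; see \cite{HJKL} and its references. We include a proof of the Gaussian-weighted cases that we use.

\begin{lemma}\label{gain}
Let $\frac12\le a\le1$. The estimate
\[
\n{w_aQ^+(f,g)}_{L^{q_3}}\lesssim\n{w_af}_{L^{q_1}}\n{w_ag}_{L^{q_2}}
\]
holds in the following cases:
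\begin{enumerate}
\item $1\le q_1,q_2\le2$ and $\frac1{q_1}+\frac1{q_2}=1+\frac1{q_3}$;
\item $q_1=\frac{12}7$, $\frac{24}{19}\le q_2\le\frac85$, $q_3=\frac83$;
\item $q_1=q_3=\frac{12}7$, $1\le q_2\le\frac65$.
\end{enumerate}
\end{lemma}

\begin{proof}
By conservation of energy, we must bound $\int f(v^*)g(u^*)h(v)\,d\mathfrak m_a$ for $f,g,h\ge0$, where $d\mathfrak m_a=w_a(u)^{-1}d\mathfrak m$. Let $\Sigma$ be a sphere of radius $\varrho$, or a plane with $\varrho=\infty$. Its area in any ball of radius $d$ is $O(\min(d,\varrho)^2)$. Hence, uniformly in $u_0$,
\[
\int_\Sigma w_a(u)^{-1}(1+|u-u_0|^{-1})\,dS(u)\lesssim\min(1,\varrho).
\]
Since $|y|=|u-u^*|$ and $|z|=|u-v^*|$, it follows that
\begin{align*}
\int f(v^*)g(u^*)(1+|y|^{-1})\,d\mathfrak m_a&\lesssim\n f_{L^1}\n g_{L^1},\\
\int f(v^*)h(v)|y|(1+|z|^{-1})\,d\mathfrak m_a&\lesssim\n f_{L^1}\n h_{L^1}.
\end{align*}
The same bounds hold with $(v^*,y)$ and $(u^*,z)$ exchanged. The first gives $(q_1,q_2,q_3)=(1,1,1)$. The Cauchy--Schwarz inequality with the weights $|y|^{\pm1}$ gives $(1,2,2)$, and with the weights $(|y|/|z|)^{\pm1}$ it gives $(2,2,\infty)$. Symmetry and multilinear interpolation prove (1).

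Integration over the plane also bounds the form by $C\n g_{L^\infty}\iint f(v^*)h(v)|v-v^*|^{-1}dv^*dv$. The Hardy--Littlewood--Sobolev inequality gives $(\frac65,\infty,6)$. By symmetry and interpolation, we get $(q_1,q_2,6)$ whenever $\frac1{q_1}+\frac1{q_2}=\frac56$.

Interpolating halfway between $(\frac{12}7,1,\frac{12}7)$ and $(\frac{12}7,4,6)$ gives (2) with $q_2=\frac85$. Interpolating halfway between $(1,1,1)$ and $(6,\frac32,6)$ gives (3) with $q_2=\frac65$. The other endpoints of (2) and (3) are contained in (1), and one more interpolation finishes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL} D. Ars\'enio and N. Lerner, \emph{An energy method for averaging lemmas}, arXiv:2006.16058.
\bibitem{BD} L. Boudin and L. Desvillettes, \emph{On the singularities of the global small solutions of the full Boltzmann equation}, Monatsh. Math. 131 (2000), 91--108.
\bibitem{CP} F. Castella and B. Perthame, \emph{Estimations de Strichartz pour les \'equations de transport cin\'etique}, C. R. Acad. Sci. Paris S\'er. I 322 (1996), 535--540.
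\bibitem{CDP19} T. Chen, R. Denlinger and N. Pavlovi\'c, \emph{Local well-posedness for Boltzmann's equation and the Boltzmann hierarchy via Wigner transform}, Comm. Math. Phys. 368 (2019), 427--465.
\bibitem{CDP21} T. Chen, R. Denlinger and N. Pavlovi\'c, \emph{Small data global well-posedness for a Boltzmann equation via bilinear spacetime estimates}, Arch. Ration. Mech. Anal. 240 (2021), 327--381.
\bibitem{CGSZ} X. Chen, Y. Guo, S. Shen and Z. Zhang, \emph{Sharp $H_x^s$ ill-posedness of the hard-sphere Boltzmann equation}, arXiv:2606.01331.
\bibitem{CH} X. Chen and J. Holmer, \emph{Well/ill-posedness bifurcation for the Boltzmann equation with constant collision kernel}, arXiv:2206.11931.
\bibitem{CSZsoft} X. Chen, S. Shen and Z. Zhang, \emph{Well/ill-posedness of the Boltzmann equation with soft potential}, arXiv:2310.05042.
\bibitem{CSZgwp} X. Chen, S. Shen and Z. Zhang, \emph{Sharp global well-posedness and scattering of the Boltzmann equation}, arXiv:2311.02008.
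\bibitem{CSZeq} X. Chen, S. Shen and Z. Zhang, \emph{Sharp global stability for the hard-sphere Boltzmann equation near equilibrium}, arXiv:2610.38759.
\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{On the Cauchy problem for Boltzmann equations: global existence and weak stability}, Ann. of Math. 130 (1989), 321--366.
\bibitem{GLPS} F. Golse, P.-L. Lions, B. Perthame and R. Sentis, \emph{Regularity of the moments of the solution of a transport equation}, J. Funct. Anal. 76 (1988), 110--125.
\bibitem{HJKL} L.-B. He, J.-C. Jiang, H.-W. Kuo and M.-H. Liang, \emph{The $L^p$ estimate for the gain term of the Boltzmann collision operator and its application}, arXiv:2404.05517.
\bibitem{JLT} P.-E. Jabin, H.-Y. Lin and E. Tadmor, \emph{Commutator method for averaging lemmas}, arXiv:2003.05047.
\bibitem{KS} S. Kaniel and M. Shinbrot, \emph{The Boltzmann equation. I. Uniqueness and local existence}, Comm. Math. Phys. 58 (1978), 65--84.
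\bibitem{Li} P.-L. Lions, \emph{Compactness in Boltzmann's equation via Fourier integral operators and applications. II}, J. Math. Kyoto Univ. 34 (1994), 429--461.
\bibitem{MS} V. Maz'ya and T. Shaposhnikova, \emph{On pointwise interpolation inequalities for derivatives}, Math. Bohem. 124 (1999), 131--148.
\bibitem{OAI} OpenAI, \emph{Nonuniqueness for the periodic hard-sphere Boltzmann equation}, preprint (2026), github.com/openai/math.
\bibitem{PW} A. Pulvirenti and B. Wennberg, \emph{A Maxwellian lower bound for solutions to the Boltzmann equation}, Comm. Math. Phys. 183 (1997), 145--160.
\bibitem{St} E. M. Stein, \emph{Note on singular integrals}, Proc. Amer. Math. Soc. 8 (1957), 250--254.
\end{thebibliography}

\end{document}
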